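\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\Supp}{Supp}
\newcommand{\eps}{\varepsilon}
\newcommand{\m}{\mathfrak m}
\newcommand{\OO}{\mathcal O}
\newcommand{\Car}{\mathsf C}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1}}
\title{Effective nonvanishing of smooth $K$-trivial varieties\\ in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
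For every $n$ there are integers $N$ and $p_0$ such that $NK_X\sim0$ for every smooth projective $n$-fold $X$ with $K_X\equiv0$ in characteristic $p>p_0$. For $n\le4$ the bound holds in every characteristic. In higher dimensions it extends to each small characteristic in which local uniformization holds in dimension less than $n$. The main step is to find a polarization on the canonical cover whose volume is controlled by its Seshadri constant.
\end{abstract}

\section{Introduction}
Two questions are basic for a mildly singular projective variety $X$ with $K_X\equiv0$.
\begin{itemize}
\item (Nonvanishing) Is $K_X$ torsion?
\item (Effectivity) Is its order bounded in terms of $\dim X$?
\end{itemize}
The second is Shokurov's index conjecture. Bernasconi, Witaszek and Xu ask for a bound that is also independent of the ground field \cite[Conjecture~1.1]{BWX}.

In characteristic zero, Masamura settled smooth fourfolds \cite{Mas}. The preprints \cite{OAI1,OAI2} treat all dimensions, relying on minimal models, abundance and the canonical bundle formula. Any bound must grow at least doubly exponentially \cite{Sin}.

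In characteristic $p$, Fan and Zhang proved nonvanishing for smooth varieties \cite{FZ}, while the results on effectivity concern low dimensions. Smooth surfaces satisfy $12K_X\sim0$ \cite{BM}, and klt surface pairs with standard coefficients have index at most $66$ if $p>42$ \cite{BWX}. Motivated by irregular threefolds, Chen, Wang and Zhang proved $60K_X\sim0$ for regular surfaces over arbitrary fields \cite{CWZ}.

We prove effectivity for smooth varieties of any dimension. Say that a prime $p$ \emph{satisfies $(\mathrm{LU}_n)$} if every valuation of a function field of transcendence degree $<n$ over an $F$-finite field of characteristic $p$ has a centre on a regular birational model. Every prime satisfies $(\mathrm{LU}_4)$ by \cite{CP}.

\begin{theorem}\label{main}
For every $n$ there are positive integers $N$ and $p_0$ with the following property. Let $X$ be a smooth projective $n$-fold with $K_X\equiv0$ over a field of characteristic $p$. Then $NK_X\sim0$ in each of these cases:
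\begin{itemize}
\item[\textup{(A)}] $p>p_0$ or $p=0$;
\item[\textup{(B)}] $n\le4$, with $p$ arbitrary;
\item[\textup{(C)}] $p$ satisfies $(\mathrm{LU}_n)$.
\end{itemize}
\end{theorem}

Here $X$ may be uniruled or non-liftable, and the order of $K_X$ is not assumed prime to $p$. The constants are not explicit. For $n\ge5$, the finitely many primes $p\le p_0$ remain conditional on local uniformization.

Theorem~\ref{main} follows from two statements about the moving Seshadri constant $\eps(L)$ of a big class $L$ at a geometric generic point.

\begin{theorem}[Section~\ref{sec:bal}]\label{bal}
For every $n$ there are $C$ and $p_0$ with the following property. Let $k$ be a separably closed field with $[k:k^p]\le p$, where $p>p_0$ or $p$ satisfies $(\mathrm{LU}_n)$. Let a finite group act on a regular, geometrically integral projective $n$-fold $Y$ over $k$ with $K_Y\sim0$. Then some invariant big class $L$ satisfies
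\[
\vol(L)\le C\,\eps(L)^n .
\]
\end{theorem}

\begin{theorem}[Section~\ref{sec:cover}]\label{cover}
For every $n$ there is $C$ with the following property, in all positive characteristics. Let $X$ be a smooth projective $n$-fold over an algebraically closed field, with $K_X$ torsion, and let $\pi$ be its twisted canonical cover \textup{(\S\ref{sec:twist})}. Then $\eps(\pi^*L)\le C\,\eps(L)$ for every big class $L$.
\end{theorem}

\subsection*{Strategy of the proof}
Our basic tool is the determinant of sections of $F^e_*\OO(D)$. Since $K\equiv0$, its class is proportional to $D$. In Section~\ref{sec:thin} these determinants replace differentiation, and we show that a small Seshadri constant comes from a fibration with small fibres. For this principle in characteristic zero, see \cite{EKL,HK,AI}.

To prove Theorem~\ref{bal}, we enlarge $L$ along these fibres while controlling it on the base. The obstruction is a rigid divisor that is big on the fibres. Section~\ref{sec:rigid} treats it by studying the Cartier operator on the Shilov boundary of a filtered ring. This uses log discrepancies in the sense of Canton \cite{Can} and a passage to bounded birational models in the spirit of \cite{HMX}. It is the only place where the characteristic is restricted.

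For Theorem~\ref{cover}, we find small subvarieties in the diagonal quotients $Y^r/\mu_N$ of the canonical cover and show that they are orbits of an algebraic group. The idea of using these quotients, a Frobenius rank estimate on the diagonal, and degree growth in $r$ to produce birational automorphisms goes back to \cite{OAI1}. No result of that paper is used. The twisted cover, which handles the $p$-part of the index, is taken from \cite{CWZ}.

\section{Preliminary}
\subsection{Notation and conventions}
\begin{itemize}
\item Until Section~\ref{sec:end}, fields are $F$-finite of characteristic $p$, and $q=p^e$. Geometric points have values in a large algebraically closed field $\Omega$. A \emph{generic point} of a variety is a geometric point over its scheme-theoretic generic point.
\item For a geometrically irreducible variety $W$, put $\overline W=(W_\Omega)_{\rm red}$. The \emph{thickness} of $W$ is the multiplicity of $W_\Omega$ along $\overline W$.
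\item A \emph{fibration} is a dominant rational map $W\dashrightarrow B$ such that $K(B)$ is algebraically closed in $K(W)$.
\item We write $D\le D'$ if $D'-D$ is pseudo-effective. For a fibration $f$ of a regular variety $Y$ and a divisor $H$ on a model of the base, $f^*H$ also denotes the push-forward to $Y$ of the pull-back.
\item Uniform bounds are proved with sequences. From Construction~\ref{thin} on, all data are sequences of fixed dimension, and assertions hold along a fixed non-principal ultrafilter. We write $a\lesssim b$ if $a/b$ is bounded, and $a\ll b$ if $a/b\to0$. A \emph{fixed} number is constant along the sequence. A sequence of primes is \emph{admissible} if it tends to infinity, or is constant and satisfies $(\mathrm{LU}_n)$.
\end{itemize}

\subsection{Approximations}
An \emph{ambient pair} $(Z,L)$ is a geometrically integral normal projective variety $Z$ with $K_Z$ Cartier and numerically trivial, together with a big class $L\in N^1(Z)_{\mathbb R}$. Our base changes keep $Z$ normal: they are separable over the original field unless $Z$ is smooth. A \emph{subvariety} $W$ is a geometrically irreducible subvariety of such a base change that meets the smooth locus and is not contained in $\mathbf B_+(L)$.

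An \emph{approximation} is an ample $\mathbb Q$-divisor $M$ on a projective birational model over $Z$ such that $L-M$ is numerically equivalent to an effective divisor. We require that neither this divisor nor the exceptional locus contain $W$. Sections of $mM$ are taken on the strict transform of $W$, with $m$ so large and divisible that they lift. For a generic point $z$ of $W$, put
\[
\eps(W)=\sup_M\eps(M|_{\overline W},z),\qquad \vol(W)=\sup_M M^{\dim W}\cdot\overline W .
\]
For $W=Z$ these are $\eps(L)$ and $\vol(L)$. We use three standard facts.
\begin{itemize}
\item[(A)] Let $D_0,\dots,D_r$ be effective Weil divisors, not all containing $W$, whose differences are numerically trivial Cartier divisors. Suppose that $aL-D_0$ is numerically equivalent to an effective divisor not containing $W$. Let $P$ be their moving part on the blow-up of their base ideal. For each $a'>a$ there is an approximation $M$ such that $a'M-P$ is $\mathbb Q$-linearly equivalent to an effective divisor not containing $W$. To see this, add a small multiple of one approximation to $P$ and perturb.
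\item[(B)] If $\eps(M,z)>\eps$ at a smooth point of an $n$-fold, then $mM$ separates $\eps m$-jets at $z$ for $m$ large. Hence its sections generate $F^e_*\OO(mM)$ near $z$ when $q$ is large and $m\ge nq/\eps$.
\item[(C)] If $M$ is nef on an $n$-fold and $D\equiv M$ is effective, then $\eps(M,z)^{n-1}\mult_zD\le M^n$. Also $\eps(M,z)^n\le M^n$.
\end{itemize}
By (A), finitely many approximations can be absorbed in one, up to a factor close to $1$, and those coming from complete linear systems are cofinal. So $\eps$ and $\vol$ are unchanged by field extension. On a product we may use sums of approximations of the factors. On a $\mu_N$-torsor we may use pulled-back approximations, by decomposing sections into eigensections. Seshadri constants do not decrease under restriction or finite pull-back, and that of a product is the minimum over the factors.

\subsection{Frobenius determinants}
\begin{definition}
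A subvariety $W$ is \emph{$\eta$-adapted} if there is an approximation $M$ with the following property. For all large $q$ there are $m\le\eta q$ and ambient sections $u_1,\dots,u_\ell$ of $mM$ such that the ideals $(u_i,\dots,u_\ell)$ form a composition series of $\OO_{Z,W}/\m_W^{[q]}$.
\end{definition}
The variety $Z$ itself is $0$-adapted.

\begin{lemma}\label{wronsk}
Let $W$ be $\eta$-adapted, $q$ large, and $\rho=[K(W):K(W)^q]$. Let $s_i$ be finitely many sections of $mM+q\beta_i$, with $\beta_i$ numerically trivial Cartier divisors on $Z$. Suppose that the images of the maps $s_i\colon\OO(-\beta_i)\to F^e_*\OO_W(mM)$ generate a subsheaf of rank $\rho$. Let $\mathcal G$ be the resulting vector bundle on a model of $W$. Then for each $\delta>0$ there is an approximation $M'$ such that
\[
(m/q+\eta+\delta)M'-c_1(\mathcal G)/\rho
\]
is $\mathbb Q$-effective. If $W$ is geometrically reduced, this also holds after a field extension, and the effective divisor can be chosen to avoid a given generic point of $W$ at which the $s_i$ generate.
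\end{lemma}
\begin{proof}
Push the products $u_js_i$ forward to $Z$. They become twisted sections of a Weil divisor $D$ such that $(m+\eta q)L-D$ is numerically effective away from $W$. The sheaf $F^e_*\OO_Z(D)$ has rank $\rho\ell$, and duality gives
\begin{equation}\label{c1}
c_1(F^e_*\OO_Z(D))\sim_{\mathbb Q}\rho\ell\Bigl(\frac Dq+\frac{q-1}{2q}K_Z\Bigr).
\end{equation}
Its fibre at $W$ is $\OO_{Z,W}/\m_W^{[q]}$, which is filtered with quotients $u_jK(W)$. Choose $\rho$ of the $s_i$, with determinant $\Delta$. The determinant of the $\rho\ell$ products restricts on $W$ to $g\Delta^\ell$, where $g\ne0$ does not depend on the choice. The $\Delta$ generate $\det\mathcal G$, so (A) applies. After a field extension, flatness preserves the filtration at all points over the generic point of $W$. Thus $g$ is a unit there.
\end{proof}

Let $W$ be geometrically reduced of dimension $n$, and let $V\subset W_{K'}$ be a subvariety containing a generic point of $W$. We say that $V$ is \emph{cut out with order $\sigma$} if some sections of some $mM$ generate an $\m_V$-primary ideal $\mathfrak a\subset\m_V^{\lceil\sigma m\rceil}$ of $\OO_{W_{K'},V}$.

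\begin{lemma}\label{adapt}
Suppose that $V$ is cut out with order $\sigma$. For every ideal $\mathfrak b\supset\m_V^a$, the ring $\OO_{W_{K'},V}/\mathfrak b$ has a composition series generated by sections of $(a/\sigma+O(1))M$. If $W$ is $\eta$-adapted, then $V$ is $(\eta+2n/\sigma)$-adapted.
\end{lemma}
\begin{proof}
Choose $c$ with $\m_V^c\subset\mathfrak a$, and sections of one multiple of $M$ that generate $\m_V$. Consider the chain of ideals $\mathfrak a^i\m_V^j+\mathfrak a^{i+1}+\mathfrak b$, where $j\le c$ and $i\le a/(\sigma m)+1$. Its successive quotients are vector spaces spanned by monomials in the chosen sections. This proves the first assertion. For the second, take $\mathfrak b=\m_V^{[q]}\supset\m_V^{nq}$ and multiply the resulting sections by the sections $u_j$ for $W$.
\end{proof}

\subsection{The twisted canonical cover}\label{sec:twist}
Let $X$ be smooth and projective over an algebraically closed field $k_0$, with $K_X$ of exact order $N$. Extend scalars to $k=k_0(t)^{\rm sep}$ and multiply a trivialization of $NK_X$ by $t$. The associated $\mu_N$-torsor $\pi\colon Y\to X$ is the \emph{twisted canonical cover}.

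Over $k_0(t)$ it is locally given by $\zeta^N=tu$, with $u$ a unit of a regular $k_0$-algebra $R$. This is a localization of $R[\zeta]$, so $Y$ is regular; compare \cite[Proposition~6.1]{CWZ}. It is geometrically integral because $K_X$ keeps exact order $N$ on the normal variety $X_\Omega$. The sheaf $\omega_Y=\pi^*\omega_X$ has a generator $\omega$ on which $\mu_N$ acts by a faithful character \cite[Lemma~7.1]{CWZ}. Finally, $N^1(X)_{\mathbb R}$ is the $\mu_N(k)$-invariant part of $N^1(Y)_{\mathbb R}$.

\section{Fibrations with small fibres}\label{sec:thin}
\subsection{A gap principle}
Let $W$ be a geometrically integral subvariety of dimension $n$ over $K$, with generic point $z$. Consider all sections $s$ of all $mM$ with $\ord_zs>\theta m$. Let $\Bs_\theta(z)\subset W_\Omega$ be the union of the components through $z$ of their common zero locus. Sections defined over $K(z)$ suffice to define it. It has positive dimension if $\theta>\eps(W)$.

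\begin{proposition}\label{gap}
Let $W$ be $\eta$-adapted, with $\eta\le1\le\eps(W)$. Let $\theta\ge1$ and $T\ge100n\theta^2$, and suppose that $\dim\Bs_\theta(z)=\dim\Bs_T(z)$. Then $\Bs_\theta(z)=\overline F$, where $F$ is the generic fibre of a fibration $W\dashrightarrow B$. There is a power $\nu$ of $p$ such that:
\begin{enumerate}
\item[\textup{(1)}] $\nu\vol(F)\le(20n\theta)^n$;
\item[\textup{(2)}] $\overline F$ is defined over $K(B)^{1/\nu}$;
\item[\textup{(3)}] $F\subset W_{K(B)}$ is cut out with order $T/(20n\theta\nu)$.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{dyson}
Let $V$ be a component of $\Bs_\theta(z)$ over $K(z)$. If a section $s$ of $mM$ over $K(z)$ has $a=\ord_zs\ge4\theta m$, then $\ord_Vs\ge a/(20n\theta)$.
\end{lemma}
\begin{proof}
Enlarge $M$ so that its Seshadri constant is almost $1$ or more. Take a real number $b>\ord_Vs$, a large $q$, and $i=\lfloor q/2b\rfloor$. In a regular local ring of dimension $c$, the ideal $(h)+\m^{[q]}$ has colength at most $\ord(h)q^{c-1}$. By (B), the products of $s^i$ with sections of $m_1M$, where $m_1$ is slightly larger than $nq$, therefore span at least half of the fibre of $F^e_*\OO((m_1+im)M)$ at $V$.

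Complete such products to a basis of that fibre by other sections. The determinant does not vanish on $V$. Each product vanishes at $z$ to order at least $ia/q-n$ as a section of the Frobenius push-forward. Lemma~\ref{wronsk} and $V\subset\Bs_\theta(z)$ give, in the limit,
\[
\frac12\Bigl(\frac a{2b}-n\Bigr)\le\theta\Bigl(n+1+\frac m{2b}\Bigr).
\]
Since $\theta m\le a/4$, we get $a/(8b)\le5n\theta/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{gap}]
Let $\overline F$ be a component of $\Bs_\theta(z)$ of maximal dimension $d$, and let $y$ be generic on it over $\overline{K(z)}$. Then $y$ is also generic on $W$. By Lemma~\ref{dyson}, the sections defining $\Bs_T(z)$ vanish on $\Bs_\theta(y)$. The closure over $\overline{K(z)}$ of a component of $\Bs_\theta(y)$ is thus an irreducible subset of $\Bs_T(z)$ containing $\overline F$, so it equals $\overline F$. Since $y$ and $z$ are conjugate over $K$, we have $\dim\Bs_\theta(y)=d$. Hence $\Bs_\theta(y)=\overline F$.

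By conjugacy again, $\Bs_\theta(z)=\overline F$, and $z$ is generic on $\overline F$ over its field of definition $K_F$. The elements of $K(z)$ algebraic over $K_F$ therefore define the fibration.

Let $V$ be the integral $K(z)$-variety underlying $\overline F$, and let $\nu$ be its thickness. By Lemma~\ref{dyson}, $V$ is cut out with order $T/(20n\theta)\ge5$. Lemma~\ref{adapt} gives a composition series modulo $\m_V^m$ generated by sections of $mM$. Their products with lifts of a basis of $H^0(V,mM)$ are independent modulo $\m_V^m$. By Lemma~\ref{dyson} they are independent modulo $\m_z^{\lceil20n\theta m\rceil}$. Counting dimensions gives
\[
\frac{\nu\,(M^d\cdot\overline F)}{d!\,(n-d)!}\le\frac{(20n\theta)^n}{n!},
\]
which proves (1).

For a geometrically non-reduced variety, a Frobenius base change followed by reduction divides the thickness by at least $p$. Hence $K_F^\nu\subset K(z)$, so $K_F^\nu\subset K(B)$. This is (2). It follows that $\nu$-th powers of functions vanishing on $\overline F$ vanish on $F_\Omega$. For (3), raise the sections cutting out $V$ to the $\nu$-th power and expand them in a $K(B)$-basis of $K(z)$.
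\end{proof}

\begin{construction}\label{thin}
Suppose that $W$ is $o(1)$-adapted and $1\le\eps(W)\lesssim1$. For all large fixed $\theta$, the dimension of $\Bs_\theta(z)$ is the same, and it is attained for some $T\gg1$ as well. Proposition~\ref{gap} gives the \emph{thin fibration} of $W$. Its generic fibre $F$ has positive dimension, satisfies $\vol(F)\lesssim1$ and $\nu\lesssim1$, and is cut out with order $\gg1$. In particular $F$ is $o(1)$-adapted. The case $F=W$ is allowed.
\end{construction}

\subsection{A polarization of the base}
From here to the end of Section~\ref{sec:bal}, $k$ is separably closed with $[k:k^p]\le p$, and $Y$ is a regular, geometrically integral projective $n$-fold over $k$ with $K_Y\sim0$. A big class is \emph{balanced} if $\vol(L)\lesssim\eps(L)^n$. After scaling, every big class has a thin fibration. By (2) above, its generic fibre has thickness at most $\nu^{n+1}\lesssim1$.

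Let $g$ be a fibration of relative dimension $d$, and let $H$ be nef and big on its base, with $g^*H\le L$. Intersecting with approximations gives
\begin{equation}\label{mixed}
\vol(L)\gtrsim\eps(L)^d\,H^{n-d}.
\end{equation}
If $\eps(H)\gg\eps(L)$, then $g$ factors through the thin fibration of $L$. Indeed, we can pull back sections of multiples of $H$ with an isolated common zero of high order.

\begin{proposition}\label{base}
Let $L$ be unbalanced, with $\eps(L)=1$ and thin fibration $f\colon Y\dashrightarrow B$ of relative dimension $d=n-j$. There is a nef and big $\mathbb Q$-divisor $H$ on a model of $B$ with
\[
f^*H\le L,\qquad \eps(H)\gg1,\qquad H^j\gtrsim\vol(L).
\]
\end{proposition}
\begin{proof}
Choose an approximation $M$ with $\eps(M)\ge1/2$ and $M^n\ge\vol(L)/2$, whose sections cut out $F$ with order $\sigma\gg1$. By flattening, we may assume that its model is flat over a normal $B$. Put $v=M^d\cdot F$, so $1\lesssim v\lesssim1$. By \cite{KM} there is a nef $\mathbb Q$-divisor $H_0$ with
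\[
\det f_*\OO(mM)\equiv\frac{m^{d+1}v}{(d+1)!}H_0+O(m^d),\qquad v\,(H_0\cdot C)=M^{d+1}\cdot f^{-1}(C)
\]
for all curves $C$.

Let $C$ pass through a generic point $b$ of $B$. Some cutting section does not vanish on $f^{-1}(C)$. Over the normalization of $C$, its divisor contains at least $\sigma m\mult_bC$ fibres. Thus $\eps(H_0)\ge\sigma$. The sequence $M^{n-i}\cdot f^*H_0^i$ is log-concave, and its terms with $i=j-1$ and $i=j$ both equal $vH_0^j$. Hence $M^n\le vH_0^j$. It remains to bound
\[
\lambda=\inf\{a: f^*H_0\le aL\}.
\]

Put $E=k(Y)$ and $Q=k(B)$. Filter $\OO_{F_\Omega}$ with quotients that are torsion-free on $\overline F$. By (C) and the Artin--Rees lemma, a nonzero section of $mM$ on $F_\Omega$ has order less than $cm$ at a generic point $z$ of $F$, for large $m$ and some $c\lesssim1$. Take $q$ large and $m$ just below $q/c$. A $Q$-basis $(e_i)$ of $H^0(F,mM)$ is then independent over $E^qQ$, since a relation would give a nonzero section in $\m_z^{[q]}$. Moreover,
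\[
[E:E^qQ]=\dim\OO_{F_\Omega,z}/\m_z^{[q]}\lesssim q^d .
\]

Choose the $e_i$ among global sections, and multiply them by one section so that they lie in degree about $3nq$. By (B), they can be completed by sections of that degree to a basis of $E$ over $E^qQ$. Choose a basis of $E^qQ$ over $E^q$ from sections of about $(2jq/\sigma)H_0$, and let $\ell$ be its size. Take the determinant over $E^q$ of the products of the two bases.

Now vary the tuple $(e_i)$ and keep everything else. After identifying $E^q$ with $E$, the determinant varies as the $(\ell/q)$-th power of $\bigwedge e_i$. These wedges generate $\det f_*\OO(mM)$. Formula \eqref{c1} gives
\[
\frac\ell q\,f^*\det f_*\OO(mM)\le\ell\,[E:E^qQ]\,(3n+2j\lambda/\sigma+o(1))L .
\]
Letting $q\to\infty$ yields $\lambda\lesssim1+\lambda/\sigma$, so $\lambda\lesssim1$. Take for $H$ a small fixed multiple of $H_0$.
\end{proof}

\section{Rigid divisors}\label{sec:rigid}
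In this section and the next, the characteristic is admissible. Write $D=P_\sigma(D)+N_\sigma(D)$ for the divisorial Zariski decomposition of a big class. A reduced divisor $\Sigma$ is \emph{rigid} if $\Sigma\subset\Supp N_\sigma(D)$ for some big $D$. In that case
\begin{equation}\label{nak}
N_\sigma(D+a\Sigma)=N_\sigma(D)+a\Sigma\qquad(a\ge0).
\end{equation}
This holds in any characteristic (compare \cite[III.1]{Nak}): a divisor violating it, mixed with small weight into members of $D$, would lower $N_\sigma(D)$. By subadditivity, $\Sigma\subset\Supp N_\sigma(D'+a\Sigma)$ for large $a$ whenever $D'+a\Sigma$ is big.

\begin{proposition}\label{key}
Let $\Sigma$ be rigid, let $f\colon Y\dashrightarrow B$ be a fibration with $\dim B>0$, and let $H$ be a nef and big $\mathbb Q$-divisor on $B$. If $f^*H+a\Sigma$ is big for large $a$, then $\eps(f^*H+a\Sigma)\gtrsim\eps(H)$ for large $a$.
\end{proposition}

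Admissibility enters only through the next lemma.

\begin{lemma}\label{LU}
Let $V\subset\mathbb A^m_Q$ be a variety of dimension $<n$, where $m$, $\deg V$ and $\log_p[Q:Q^p]$ are bounded. There is a fixed $c_2$ with the following property. Every valuation of $Q(V)/Q$ has a centre on a regular birational model, at which the coordinates have a common denominator of order at most $c_2$.
\end{lemma}
\begin{proof}
Otherwise choose valuations for which the least possible order is infinite or tends to infinity. The ideals of the $V$ are generated in bounded degree and define a variety $V^*$ over the ultraproduct $Q^*$ \cite{DS}. The valuations induce one on $Q^*(V^*)$. The field $Q^*$ has characteristic zero, or is $F$-finite of a characteristic satisfying $(\mathrm{LU}_n)$. So this valuation has a centre on a regular affine model.

That model, the birational map and a common denominator are given by finitely many polynomials. They descend in bounded degree to almost all members of the sequence. Regularity descends by the Jacobian criterion; in constant characteristic, include the derivations dual to a $p$-basis of $Q$. B\'ezout's inequality now bounds the order of the denominator at every point, a contradiction.
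\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
Put $L=f^*H+a\Sigma$, where $a$ is a large integer. If the assertion fails, we may scale so that $1\le\eps(L)\le2$ and $\eps(H)\gg1$. Then $f$ factors through the thin fibration $f_1$ of $L$. Let $H_1$ be given by Proposition~\ref{base}, and replace $(f,H)$ by $(f_1,H+H_1)$. The new class lies between $L$ and $2L$. After increasing $a$, we may assume
\[
\Sigma\subset\Supp N_\sigma(L),\qquad\eps(L)\ge1,\qquad \sup_MM^d\cdot F\lesssim1,\qquad \eta:=10n/\eps(H)\ll1,
\]
where $F$ is the generic fibre of $f$ and $d=\dim F$ satisfies $0<d<n$.

\step{Step 1: A filtered ring.}
Take $H$ effective, with $a_0H$ Cartier. Put $U=Y\setminus\Sigma$, $E=k(Y)$ and $Q=k(B)$. For $m\in a_0\mathbb N$ let
\[
R_m=H^0(U,mf^*H)\subset E .
\]
By \eqref{nak}, $R_m=H^0(Y,mL)$. Other real indices are rounded down to $a_0\mathbb N$. The ring $A=\bigcup QR_m$ has fraction field $E$. It carries the degree function $\|u\|=\inf\{m/i: u^i\in QR_m\}$.

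A generator $\omega$ of $\omega_Y$ turns the Frobenius trace into a $p^{-1}$-linear map $\Car\colon E\to E$. This map generates $\mathcal Hom(F_*\OO_Y,\OO_Y)$, and $\Car^e(R_{qm})\subset R_m$ for $m\in a_0\mathbb N$. Choose $m_0>2n$ in $a_0\mathbb N$. The spaces $\Car^e(R_{qm_0})\subset R_{m_0}$ decrease with $e$ and are nonzero by (B). Let $c\ne0$ lie in all of them.

Writing $c=\Car^i(v)$ gives $cu=\Car^i(vu^{p^i})$. Hence, for $u\in A$ and real $l$,
\begin{equation}\label{tr1}
\|u\|+m_0<ql\ \Longrightarrow\ \Car^e(cu)\in\Car^i(QR_{p^il})\quad\text{for all large }i.
\end{equation}
Sections of $p^i\eta H$ span $Q$ over $Q^{p^i}$. Therefore, for $m\in a_0\mathbb N$,
\begin{equation}\label{tr2}
\|u\|+m_0<q(m-\eta)\ \Longrightarrow\ \|\Car^e(cu)\|\le m .
\end{equation}

\step{Step 2: The Shilov boundary.}
By \cite[Theorem~1.3.1]{Ber}, there is a compact set $\mathfrak B$ of functions $w\colon A\to[-\infty,\infty)$ such that each $-w$ is a semivaluation trivial on $Q$, and $\|u\|=\max_{\mathfrak B}w(u)$ for $u\neq0$. Take $\mathfrak B$ minimal, by Zorn's lemma. Every nonempty open subset then has a \emph{peak function}: an element $\psi$ that attains $\|\psi\|$ only in that subset.

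The finite values of $w$, together with $a_0$, generate a subgroup of $\mathbb R$. Let $g(w)$ be its positive generator if it is discrete, and $0$ otherwise. We claim that
\begin{equation}\label{ineq}
w(\Car^e(cu))\le\frac{w(u)+m_0}q+\eta+g(w)\qquad(w\in\mathfrak B,\ u\in A).
\end{equation}
Put $x=\Car^e(cu)$ and fix $\delta>0$. Choose finitely many $h\in A$ whose values $w(h)$ are $\delta$-dense in that subgroup modulo $a_0$. Take a peak function $\psi$ for a neighbourhood of $w$ on which the values of $u$, $x$ and these $h$ vary by less than $\delta$. For large $i$,
\[
\tfrac1q\|uh^q\psi^{qi}\|\le\tfrac1qw(u)+w(h)+i\|\psi\|+2\delta,\qquad
\|xh\psi^i\|\ge w(x)+w(h)+i\|\psi\|-2\delta .
\]
By \eqref{tr2}, the open interval from $(w(u)+m_0)/q+\eta+2\delta$ to $w(x)-2\delta$, translated by $w(h)+i\|\psi\|$, contains no multiple of $a_0$. Its length is therefore at most $g(w)+2\delta$, which proves the claim. If $w(u)=-\infty$, use an arbitrarily negative number in place of $w(u)$.

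Choose $c_1\in A$ such that $A[1/c_1]$ is the coordinate ring of an affine open subset of the generic fibre of $f|_U$. This ring is regular. For each $s\ne0$, some $\Car^e(csA)$ therefore contains a power of $c_1$. By \eqref{ineq}, every $w$ in the open set $\mathfrak B_0=\{w(c_1)>-\infty\}$ is finite on $A\setminus\{0\}$. Clearing denominators in \eqref{ineq} gives
\begin{equation}\label{disc}
w(\Car^es)-w(s)/q\le\eta+g(w)+(m_0-w(c))/q\qquad(w\in\mathfrak B_0,\ s\in E^\times).
\end{equation}

\step{Step 3: Divisorial points.}
Let $\mathfrak B_1$ consist of the $w\in\mathfrak B_0$ such that $g(w)\le\eta$ or $w\le0$ on $A$. We show that it is dense in $\mathfrak B_0$.

Let $w\in\mathfrak B_0\setminus\mathfrak B_1$, and let $\xi_1,\dots,\xi_r$ be regular parameters at its centre on $Y$. Some multiple $s$ of $(\xi_1\cdots\xi_r)^{q-1}$ has $\Car^es=1$. So \eqref{disc} gives $rg(w)\le\eta+g(w)<2g(w)$. Hence $w=-t\ord_D$, where $D$ is a component of $\Sigma$ dominating $B$, $t>\eta$, and $t/a_0\in\mathbb Q$.

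If density fails, a nonempty open subset of $\mathfrak B$ consists of such points for a single $D$. Its peak function $\psi$ attains $\|\psi\|\ge0$ at the largest multiple $w=-t\ord_D$ in $\mathfrak B$, which thus lies in this subset. Multiplying a high power of $\psi$ by an element with a pole along $D$, we may assume $\|\psi\|>0$. For every $u\ne0$ we then have $\|u\psi^i\|=w(u\psi^i)$ for large $i$.

Choose $x_1,\dots,x_d\in A$ with the same order along $D$, such that the ratios $x_j/x_1$ with $j>1$ give a transcendence basis of $k(D)/Q$. For large $e$, take $s$ as above and $h\in A$ such that all $u_j=s(x_jh)^q/c$ lie in $A$. Put $y_j=x_jh=\Car^e(cu_j)$. After multiplying $h$ by a suitable element and a high power of $\psi$, we have $w(y_j)=m\in a_0\mathbb N$ and
\[
\|u_j\|=w(u_j)\le qm-(q-1)t-w(c)<q(m-t/2)-m_0 .
\]
We may take $m$ so large that $R_m$ defines a birational map. By \eqref{tr1}, the $y_j$ lie in the $Q$-space $\mathcal W=\Car^i(QR_{p^i(m-t/2)})$ for large $i$.

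The space $\mathcal W$ is a quotient of a sum of copies of $F^i_*Q$, and the images of sections of $p^i(t/2)H$ lie in $R_m$. Spread $\mathcal W$ out near a general $b\in B(k)$, with local parameters $b_l$. Since $t>\eta$, those sections generate the Frobenius push-forward modulo $\m_b^2$. Thus $R_m$ contains elements congruent modulo $\m_b^2\mathcal W$ to each $y_j$ and each $b_ly_1$. It follows that the map defined by $R_m$ is generically finite on $D$.

Let $D'\ne D$ be a general very ample prime divisor. Its image under this map does not contain the image of $D$. So some $\phi\in R_{im}$ vanishes along $D'$ and has $w(\phi)=im$. Multiply a power of $\phi$ by a function that has a pole along $D$ and no poles outside $D\cup D'$. The product lies in some $R_{m'}$ and has $w>m'$. This is a contradiction.

\step{Step 4: A bounded model.}
Suppose that finitely many $\varphi_j\in A$ generate $E$ over $Q$, and that $w(\varphi_j)\le\tau$ on $\mathfrak B_1$, where $\tau>0$. By Step~3, $\|c_1\varphi_j^i\|\le\|c_1\|+i\tau$ for all $i$. Hence their common polar divisor on a model of $F$ is at most $(\tau+\delta)M$, for any $\delta>0$ and a suitable $M$. The affine variety $V$ with coordinates $\varphi_j$ therefore satisfies
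\begin{equation}\label{deg}
1\le\deg V\le\tau^d\sup_MM^d\cdot F\lesssim\tau^d .
\end{equation}

For large $q$, put $S=\Car^e(cR_{(2n+5)q})$. By \eqref{ineq}, $w\le2n+6$ on $S$ for all $w\in\mathfrak B_1$. We claim that $Q(S)=E$. Otherwise a nonzero $Q$-derivation $\partial$ kills $S$, or two distinct $Q$-embeddings $E\to\Omega$ agree on $S$. The maps $u\mapsto(\Car^e(cu))^q$ and $u\mapsto(\partial\Car^e(cu))^q$ are nonzero differential operators over $\mathbb F_p$, of order at most $(n+2)q$. But $R_{(2n+5)q}$ separates jets of that order at any two generic points, since $\eps(L)\ge1$. Being a $k$-vector space, it also separates jets over $\mathbb F_p$, by Nakayama's lemma. This proves the claim.

By \eqref{deg}, $S$ defines a birational model of bounded degree. Take $d$ general elements of $QS$, and then adjoin elements of $S$ one at a time. We obtain boundedly many generators $\varphi_j$ of $E/Q$, still with $\deg V\lesssim1$.

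\step{Step 5: The contradiction.}
Let $w\in\mathfrak B_1$ have $g(w)\le\eta$. Take the regular model and the denominator $h$ from Lemma~\ref{LU}. Since $Y$ is regular and proper, $\omega$ is regular on this model. Write $\omega=h_0\omega_0$ at the centre of $w$, with $\omega_0$ a local generator. Then $\Car^e(s)=\Car_0^e(sh_0^{1-q})$, where $\Car_0$ is the operator defined by $\omega_0$.

The element $h^{\lfloor(q-1)/c_2\rfloor}$ does not lie in $\m^{[q]}$, so some multiple $s_0$ of it has $\Car^e_0s_0=1$. Applying \eqref{disc} to $s=s_0h_0^{q-1}$ gives
\[
w(\varphi_j)\le-w(h)\le2c_2\eta .
\]
Thus \eqref{deg} holds with $\tau=2c_2\eta\ll1$, which is absurd.
\end{proof}

\section{Balanced polarizations}\label{sec:bal}
Let a finite group act on $Y$. For a fibration $f$, let $\mathcal V_f\subset N^1(Y)_{\mathbb R}$ be spanned by the pull-backs of Cartier divisors on models of its base. Let $\mathcal V_f^+$ be its pseudo-effective part. A \emph{positive functional} is an invariant linear form on $N^1(Y)_{\mathbb R}$ that is nonnegative on pseudo-effective classes.

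\begin{lemma}\label{ray}
Let $L$ be unbalanced, with thin fibration $f$. If $D\in L+\mathcal V_f$ is pseudo-effective, then $\sup_{\lambda\ge0}\vol(L+\lambda D)\gg\vol(L)$.
\end{lemma}
\begin{proof}
Normalize $\eps(L)=1$, take $H$ from Proposition~\ref{base}, and put $L_\lambda=L+\lambda D$. We may assume that the supremum is finite. For an ample class $A\le L$ we have $A^{n-1}\cdot P_\sigma(L_\lambda)\le\vol(2L_\lambda)$. Thus $P_\sigma(L_\lambda)$ is bounded in $\lambda$, and $N_\sigma(L_\lambda)/\lambda\to D$.

The class $D+af^*H$ is big for large $a$. So for large $\lambda$, Proposition~\ref{key} applies to $\Sigma=\Supp N_\sigma(L_\lambda)$. By \eqref{nak} and \eqref{mixed},
\[
\vol(L_\lambda)\ge\vol(f^*H+a\Sigma)\gtrsim\eps(H)^d\,H^{n-d}\gg\vol(L).\qedhere
\]
\end{proof}

Along this ray the fibres of $f$ may themselves become unbalanced. We correct this by induction on their dimension.

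\begin{proposition}\label{improve}
Let $L$ be invariant and unbalanced, with thin fibration $f$ of relative dimension $d$. Let $\gamma$ be a positive functional with $\gamma(L)\le1$, and fix $\delta>0$. There are an invariant class $L'\ge L$ and a positive functional $\gamma'$, with $\gamma'\ge\gamma$ on $\mathcal V_f^+$, such that
\[
R:=\eps(L')/\eps(L)\gg1,\qquad\vol(L')\le R^{d+\delta}\vol(L),\qquad\gamma'(L')\le R^\delta .
\]
\end{proposition}
\begin{proof}
Normalize $\eps(L)=1$ and take $H$ from Proposition~\ref{base}. The fibration $f$ is equivariant, so $\mathcal V_f$ is stable under the group. Since $\vol^{1/n}$ is concave and homogeneous, there is a positive functional $\gamma_0$ with $\gamma_0(L)=1$ and $\vol(P)\le\gamma_0(P)^n\vol(L)$ for all big $P$. By increasing $\gamma$, we may assume that $\gamma\ge\gamma_0$ and $\gamma>0$ on nonzero pseudo-effective classes, with $\gamma(L)\le3$.

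Let $D$ minimize $\gamma$ on the pseudo-effective part of $L+\mathcal V_f$. This minimum is a convex homogeneous function of $L$ modulo $\mathcal V_f$. Subtract from $\gamma$ a supporting linear form of that function at $L$. After averaging over the group, we obtain an invariant $D$ and a positive functional $\gamma_1$ with
\[
\gamma_1=\gamma\text{ on }\mathcal V_f,\qquad\gamma_1(D)=0,\qquad\gamma_1(L)\le3 .
\]
By Lemma~\ref{ray}, some $L_1=L+\lambda D$ has $\vol(L_1)=S\vol(L)$, where $1\ll S^2\ll\eps(H)$. Note that $\gamma_1(L_1)\le3$.

Fix a large number $a$. Consider invariant classes $L'\ge L_1$ and positive functionals $\gamma'$ with $\gamma'\ge\gamma$ on $\mathcal V_f^+$. Write $R=\eps(L')$ and $b=\max\{1,\gamma'(L')\}$. Choose a pair for which
\[
\Psi=\frac{\vol(L')}{\vol(L)}\cdot\frac{b^a}{R^{d-1/2}}
\]
is at most twice its infimum. By \eqref{mixed} and comparison with $(L_1,\gamma_1)$,
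\[
R^{1/2}b^a\lesssim\Psi\lesssim S .
\]
Hence $R\ll\eps(H)$. So $L'$ is unbalanced, and $f$ factors through its thin fibration $f'$. In particular $\mathcal V_f^+\subset\mathcal V_{f'}^+$.

Suppose that $f'$ has relative dimension $d'<d$. Apply the induction hypothesis to $(L',\gamma'/b)$ with a small fixed $\delta'$, and multiply the resulting functional by $b$. The new pair is allowed, and $\Psi$ is multiplied by at most $(R')^{d'-d+1/2+(a+1)\delta'}\ll1$. This contradicts our choice. Thus $f'=f$.

Proposition~\ref{base} now gives $H'$ with $f^*H'\le L'$ and $(H')^{n-d}\gtrsim\vol(L')/R^d$. Since $\gamma_0(f^*H')\le\gamma'(f^*H')\le b$, formula \eqref{mixed} yields
\[
(H')^{n-d}\lesssim\vol(L+f^*H')\le(1+b)^n\vol(L).
\]
Therefore $S\le\vol(L')/\vol(L)\lesssim b^nR^d$. As $b\lesssim S^{1/a}$, taking $a\ge2n$ gives $R\gtrsim S^{1/(2d)}\gg1$ and $b\lesssim R^{2d/a}$. For $a$ large enough, all assertions follow.
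\end{proof}

\begin{proof}[Proof of Theorem~\ref{bal}]
If the theorem fails, there is a sequence of admissible characteristic on which no invariant class is balanced. Choose invariant $L$ such that $\vol(L)/\eps(L)^n$ is at most twice its infimum. Proposition~\ref{improve}, with $\delta=1/2$, multiplies this ratio by at most $R^{d+1/2-n}\ll1$. This is a contradiction.
\end{proof}

\section{Seshadri constants on the canonical cover}\label{sec:cover}
We prove Theorem~\ref{cover}; the characteristic is arbitrary. Suppose, for a contradiction, that
\[
\eps(L)=1\quad\text{and}\quad\eps(\pi^*L)\gg1 .
\]
For fixed $r$, let $Z_r=Y^r/\mu_N$ be the diagonal quotient. The variety $Y^r$ is Gorenstein, and it is regular in codimension one because $Y$ is regular and geometrically reduced. Thus $Y^r$ and $Z_r$ are normal. With the pull-back of $L\boxplus\dots\boxplus L$, they are ambient pairs.

If a subvariety $\widetilde V\subset Y^r$ has image $V\subset Z_r$, then $K(\widetilde V)$ is a Kummer extension of $K(V)$. So $\widetilde V\to V$ is generically a torsor under a subgroup scheme of $\mu_N$. All subvarieties below contain a point each of whose coordinates is generic on $Y$. The Seshadri constant at such a point is $\gg1$ on $Y^r$ and at least $1$ on $Z_r$.

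\subsection{Separability}
The next lemma is a quantitative form of the Gauss map argument of \cite{JW} and \cite[\S5.2]{CWZ}.

\begin{lemma}\label{sep}
Let $\widetilde V\subset Y^r_K$ be $\eta$-adapted and of positive dimension, with $K$ algebraically closed in $E=K(\widetilde V)$. If $\vol(V)\lesssim1$ and $\eta\vol(V)\le1/5$, then $\widetilde V$ is geometrically reduced.
\end{lemma}
\begin{proof}
Choose a $p$-basis $c_1,\dots,c_l\in K$ of $E^pK/E^p$. For $c\in K$, write $dc=\sum a_idc_i$ in $\Omega^1_{E/\mathbb F_p}$. Taking degree-zero parts for the Kummer grading shows that $a_i\in K(V)$.

Suppose that $a_1\ne0$. Replacing $c_1$ by $c$ changes the monomial basis $(c^I)$ of $E^pK/E^p$. The determinant of this change is $a_1^{p^l(p-1)/2}$ up to $\mathbb F_p^\times$, by the Wronskian of $1,c,\dots,c^{p-1}$.

By (B), sections of $mM$ with $m/q\ll1$ contain a basis of $E$ over $E^qK^{q/p}$. Multiply it by the $(q/p)$-th powers of either monomial basis. The two Frobenius determinants have ratio $a_1^{\rho(p-1)/(2p)}$, up to a constant. By Lemma~\ref{wronsk}, the polar divisor of $a_1$ is at most $4(\eta+o(1))M'$.

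Intersect with $(M')^{\dim V-1}$ and push down to $\overline V$. If $a_1$ were nonconstant, its fibre through a generic point would give $1\le4(\eta+o(1))\vol(V)$, which is false. So $a_1\in K$, and likewise all $a_i\in K$.

The commuting derivations $\partial/\partial c_i$ therefore preserve $K$. Their $p$-th powers vanish, and their common kernel in $K$ is $K\cap E^p=K^p$. Hence $[K:K^p]\le p^l$, which says that $E/K$ is separable.
\end{proof}

We apply this as follows. Let $\widetilde W$ and its image $W$ be geometrically integral and adapted, and take a fibration of $W$ from Proposition~\ref{gap}. The algebraic closure of its base field in $K(\widetilde W)$ defines a fibration of $\widetilde W$. Call its generic fibre the \emph{lifted fibre}. The lifted fibre and its image are cut out by the same sections as the original fibre. Lemma~\ref{adapt} makes them adapted, and Lemma~\ref{sep} applies once the order is large enough.

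Start with the thin fibration of $X$. Its lifted fibre $\widetilde F$ is geometrically integral. Let $d$ be its dimension, $F$ its image in $X$, and $\kappa$ the separable closure of its base field. We now work over $\kappa$. Let $S_r\subset Z_r$ be the image of $\widetilde F^r$. Both $\widetilde F^r$ and $S_r$ are $o(1)$-adapted, by pulling back the sections that cut out $F$.

\subsection{An estimate on the diagonal}
\begin{lemma}\label{diag}
There is a fixed $C_0$ such that $\eps(S_r)\le C_0r^2$ for every fixed $r$.
\end{lemma}
\begin{proof}
Work over $\Omega$. By (C) there is a fixed $w\ge1$ such that every effective divisor at most $M|_F$, for any $M$, has multiplicity at most $w$ at a generic point. Put $\lambda=1/(40d^drw)$, and suppose that $\eps(S_r)>rd/\lambda$. Choose an approximation $M$ on $X$ witnessing this inequality. Let $\alpha$ be the restriction of $K_X$ to the normalized strict transform of $F$.

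Take $q$ large, $m$ about $\lambda q$, and $\rho=q^d$. Apply (B) to $S_r$ and take the degree-zero part over $F^r$. We find that $\Omega(F^r)$ is spanned over its $q$-th powers by the products
\begin{equation}\label{prod}
s_1\otimes\dots\otimes s_r,\qquad s_i\in H^0(mM+qb_i\alpha),\qquad\textstyle\sum b_i\alpha\sim0 .
\end{equation}
Let $\mathcal G$ be the rank $\rho$ bundle generated by all sections of all $mM+qb\alpha$. Lemma~\ref{wronsk} applies after multiplication by one conductor section. It gives $M'$ with $c_1(\mathcal G)/\rho\le2\lambda M'$ and $M\le2M'$.

Let $x$ be generic on $F$ over the field of definition of these data. Some $\rho^r$ of the products \eqref{prod} have nonzero determinant in $\mathcal G^{\boxtimes r}$. By the K\"unneth formula, its order at $(x,\dots,x)$ is at most $2\lambda rw\rho^r\le\rho^r/20$. The products therefore span at least $19\rho^r/20$ dimensions of $(\OO_x/\m_x^{[q]})^{\otimes r}$.

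Consider the bundle $\mathcal J=(F^{e*}\mathcal G)^{\otimes(r-1)}\otimes\OO(mM)$. It has rank $\rho^{r-1}$, and $c_1(\mathcal J)\le2\lambda rq\rho^{r-1}M'$. Since the twists cancel, each product \eqref{prod} gives a global section
\[
F^{e*}s_1\otimes\dots\otimes F^{e*}s_{r-1}\otimes s_r\in H^0(\mathcal J).
\]
Its class modulo $\m_x^{[q]}$ is the value of that product at $(x,\dots,x)$. Hence the sections of $\mathcal J$ vanishing to order at least $q/4$ at $x$ span at least $\rho^r/4$ dimensions modulo $\m_x^{dq}$.

There are at most $(dq)^d$ monomials of degree less than $dq$. So at least $\rho^{r-1}/(4d^d)$ of these sections have the same leading monomial and independent leading coefficients. They are generically independent. Complete them to a generic basis with twisted sections, which generate $\mathcal J$. The determinant has order at least $q\rho^{r-1}/(16d^d)$ at $x$. But its order is at most $2\lambda rqw\rho^{r-1}=q\rho^{r-1}/(20d^d)$, a contradiction.
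\end{proof}

\subsection{Proof of Theorem~\ref{cover}}
\step{Step 1: Fibres of bounded dimension.}
Let $\widetilde W_r$ be the lifted fibre of the thin fibration of $S_r$, and let $W_r$ be its image. They are geometrically integral and $o(1)$-adapted, and $\vol(W_r)\lesssim1$ for fixed $r$. Curves that nearly compute $\eps(S_r)$ lie in $W_r$, so $\eps(W_r)\le C_0r^2$.

The fibres of the first projection $Z_r\to X$ are copies of $Y^{r-1}$. If $W_r\to X$ had fibres of dimension $i>0$, then $\vol(W_r)\ge\eps(\pi^*L)^i\gg1$. Hence this map is generically finite onto its image, and $\dim W_r\le d$.

Choose the generic points of the $S_r$ compatibly. Pulling back sections shows that $W_{r+1}$ projects into $W_r$. For $r$ beyond a fixed bound the dimensions are equal, so these projections are dominant and generically finite.

\step{Step 2: A birational projection.}
Let $e(r,\theta)$ be the dimension of $\Bs_\theta$ on $W_r$. It is nondecreasing in $\theta$. By pulling back sections, it is nonincreasing in $r$ for large $r$. Fix a large integer $\tau$ and put
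\[
r_i=\tau-i\lfloor\tau/2d\rfloor,\qquad\theta_0=2C_0\tau^2,\qquad\theta_{i+1}=\theta_i^{2d+2}.
\]
The numbers $e(r_i,\theta_i)$ for $0\le i\le d$ are nondecreasing and lie in $[1,d]$. So two consecutive ones agree. For this $i$, the function $e(r,\theta)$ has a constant value $e$ on $[r_{i+1},r_i]\times[\theta_i,\theta_{i+1}]$.

For $r$ in this range, apply Proposition~\ref{gap} to $W_r$ with $\theta=\theta_i$ and $T=\theta_{i+1}$. Let $\widetilde V_r$ be the lifted fibre and $V_r$ its image. Then
\[
1\le\vol(V_r)\le(20d\theta_i)^d,
\]
and $\widetilde V_r$ is geometrically integral by Lemma~\ref{sep} when $\tau$ is large. The projections $V_{r+1}\to V_r$ are dominant, and the product of their degrees is at most $(20d\theta_i)^d$. This is polynomial in $\tau$, while there are $\lfloor\tau/2d\rfloor$ projections. For large $\tau$, one of them with $r+2\le r_i$ is birational. Then $\widetilde V_{r+1}\to\widetilde V_r$ is birational too, because both covers are generated by the Kummer element of the first factor.

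\step{Step 3: An algebraic group.}
For $j=r,r+1,r+2$, the variety $\widetilde V_j$ is the generic fibre of a separable fibration of $\widetilde F^j$ over $\kappa$. These fibrations are invariant under permutations of the factors. Write $y\sim y'$ if $y$ is generic on $\widetilde F^j$ and $y'$ is generic, over $y$, on its fibre.

Suppose that $(y,x)\sim(y',x')$ in $\widetilde F^r\times\widetilde F$. Step~2 gives $\kappa(y,y',x)=\kappa(y,y',x')$, and a dimension count shows that $x$ is generic over $(y,y')$. Thus $x'=gx$ for a birational automorphism $g=g_{y',y}$ of $\widetilde F$ defined over $\kappa(y,y')$. Its field of definition $\kappa(g)$ is a regular extension of $\kappa$.

Since $\dim\widetilde V_{r+2}=e$, we have $(y,x_1,x_2)\sim(y',gx_1,gx_2)$ for independent generic $x_1,x_2$. By symmetry, we can replace one coordinate of $(y,y')$ by $(x_1,gx_1)$ without changing $g$. After $r$ replacements, $g=g_{gx,x}$ for $x\in\widetilde F^r$ generic over $g$.

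Let $g'$ be an independent conjugate of $g$, and take $x$ generic over both. Then $x\sim gx\sim g'gx$, and $g'gx$ is generic on the fibre over $(x,g)$. Hence $g'g$ is a conjugate of $g$, independent of $g$. Also $g^{-1}$ is a conjugate of $g$. Any two of $g$, $g'$ and $g'g$ generate the same field. By Weil's theorem \cite{Weil}, $g$ is the generic element of a smooth connected $\kappa$-group $G$ acting faithfully on a birational model of $\widetilde F$.

\step{Step 4: The contradiction.}
Call a top form on $\widetilde F$ \emph{regular} if it is a section of the dualizing sheaf on every normal model over $\kappa$. Regular forms make up a finite-dimensional representation of $G$. It contains the form induced by $\omega$, because $Y$ is regular and proper and $\widetilde F$ is a separable base change of a generic fibre of $Y$.

The group $G$ contains no nontrivial torus. Indeed, such a torus is split over $\kappa$, so $\widetilde F$ would be birational to a product with $\mathbb P^1$ and would have no regular forms. Maximal tori of smooth groups remain maximal under field extension \cite[Lemma~C.4.4]{CGP}. Hence $G$ acts on regular forms through a unipotent group.

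The map $\widetilde V_r\to V_r$ is generically a torsor under some $\mu_{N'}\subset\mu_N$, where
\[
N'=\vol(\widetilde V_r)/\vol(V_r)\gg1 .
\]
This subgroup preserves $\widetilde F$, $\widetilde V_r$ and $\widetilde V_{r+1}$. Thus $g_{hy',y}=h\circ g_{y',y}$ for every point $h$ of $\mu_{N'}$ with values in an Artinian algebra. So $h$ acts on $\widetilde F$ as a point of $G$. A unipotent triangular matrix with eigenvector $\omega$ fixes $\omega$. This contradicts the faithfulness of the character of $\mu_N$ on $\omega$.\qed

\section{Effective nonvanishing}\label{sec:end}
\begin{proof}[Proof of Theorem~\ref{main}]
First take a sequence of smooth projective $n$-folds $X$ with $K_X\equiv0$ over fields $\overline{\mathbb F}_p$ of admissible characteristic. Over these fields $K_X$ is torsion. Let $\pi\colon Y\to X$ be the twisted canonical cover. Apply Theorem~\ref{bal} to the group of $k$-points of its covering group. This gives a big class $L$ on $X$ such that $\pi^*L$ is balanced. By (C) and Theorem~\ref{cover},
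\[
\ord(K_X)=\frac{\vol(\pi^*L)}{\vol(L)}\lesssim\frac{\eps(\pi^*L)^n}{\eps(L)^n}\lesssim1 .
\]
Hence there are $N$ and $p_0$ such that $NK_X\sim0$ over $\overline{\mathbb F}_p$ whenever $p>p_0$ or $p$ satisfies $(\mathrm{LU}_n)$.

Over an arbitrary field, we may assume that $X$ is geometrically connected. Spread it out to a smooth projective family over an integral scheme of finite type over $\mathbb F_p$, or over $\mathbb Z[1/p_0!]$ in characteristic zero. Numerical triviality specializes, so $NK$ is trivial on every closed fibre. Upper semicontinuity gives $H^0(X,NK_X)\ne0$, and therefore $NK_X\sim0$. This proves (A) and (C). Case (B) follows from (C) and \cite{CP}.
\end{proof}

\end{document}
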